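\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\F{\mathcal{F}}
\def\G{\mathcal{G}}
\def\Z{\mathbb{Z}}

\begin{document}
\title[Minimal covers and the simplex conjecture]{Minimal covers in hypergraphs and the Erd\H{o}s--Chv\'atal simplex conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Erd\H{o}s--Chv\'atal simplex conjecture for all parameters: if $k\ge d+1\ge3$ and $n\ge (d+1)k/d$, then the stars are the only largest families of $k$-subsets of $[n]$ without a $d$-simplex.
The same theorem settles the simplex-cluster conjecture of Keevash and Mubayi and the strong simplex conjecture of Mubayi and Ramadurai.
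The proof splits a family by its traces on a small set and combines a weighted inequality for nested families with a shadow count, following the scheme used by Frankl and by Han for hypergraph matchings.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Simplices in uniform families}

Write $[n]=\{1,\dots,n\}$, and let $\binom{V}{k}$ be the family of $k$-subsets of a set $V$.
Sets $F_1,\dots,F_{d+1}$ form a \emph{$d$-simplex} if they have no common point, but any $d$ of them have one.
A \emph{star} in $\binom{[n]}k$ consists of all $k$-sets through a fixed point.
It has $\binom{n-1}{k-1}$ members and contains no simplex.
The following conjecture was made by Chv\'atal \cite{Chv} in 1974, after Erd\H{o}s \cite{Erd} had raised the case $d=2$.

\begin{conjecture}\cite{Chv}\label{conj:simplex}
Let $k\ge d+1\ge 3$ and $n\ge (d+1)k/d$.
If $\F\subseteq\binom{[n]}k$ contains no $d$-simplex, then $|\F|\le\binom{n-1}{k-1}$, with equality only for a star.
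\end{conjecture}

The bound on $n$ is necessary, because for smaller $n$ any $d+1$ sets of size $k$ have a common point.

Two stronger conjectures have been studied.
A \emph{$d$-simplex-cluster} is a $d$-simplex of $k$-sets whose union has at most $2k$ points.
A \emph{strong $d$-simplex} is a $d$-simplex $F_1,\dots,F_{d+1}$ together with a further set $F_0$ that meets the intersection of any $d$ of $F_1,\dots,F_{d+1}$.

\begin{conjecture}\cite{KM}\label{conj:cluster}
Let $k\ge d+1\ge 3$ and $n>(d+1)k/d$.
If $\F\subseteq\binom{[n]}k$ contains no $d$-simplex-cluster, then $|\F|\le\binom{n-1}{k-1}$, with equality only for a star.
\end{conjecture}

\begin{conjecture}\cite{MR}\label{conj:strong}
Let $k\ge d+1\ge 3$ and $n>(d+1)k/d$.
If $\F\subseteq\binom{[n]}k$ contains no strong $d$-simplex, then $|\F|\le\binom{n-1}{k-1}$, with equality only for a star.
\end{conjecture}

Conjecture~\ref{conj:simplex} was proved by Chv\'atal \cite{Chv} for $k=d+1$, by Frankl \cite{F76} for $n<dk/(d-1)$, by Frankl and F\"uredi \cite{FF} for $n\ge n_0(k,d)$, and by Mubayi and Verstra\"ete \cite{MV} for $d=2$.
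Keller and Lifshitz \cite{KL} proved it for $n\ge n_0(d)$.
For Conjecture~\ref{conj:cluster}, Keevash and Mubayi \cite{KM} and Lifshitz \cite{Lif} treated ranges in which $n$ is large and $k$ is linear in $n$.
Conjecture~\ref{conj:strong} was proved by Jiang, Pikhurko and Yilma \cite{JPY} for $k\ge d+2$ and $n\ge n_0(k,d)$, and by Feng and Liu \cite{FL} for $k=d+1$.
The strongest result we know that does not require $n$ to be large is due to Currier.

\begin{theorem}\cite{Cur}\label{thm:currier}
Conjectures~\ref{conj:simplex} and~\ref{conj:cluster} hold when $d\ge3$ and $n\ge 2k-d+2$.
\end{theorem}

Our main result finds a single configuration that serves for all three conjectures.

\begin{theorem}\label{thm:main}
Let $k\ge d+1\ge3$ and $n\ge (d+1)k/d$.
Suppose that $\F\subseteq\binom{[n]}k$ has at least $\binom{n-1}{k-1}$ members and is not a star.
Then $\F$ contains a strong $d$-simplex $F_0,F_1,\dots,F_{d+1}$ with $|F_0\cup F_1\cup\dots\cup F_{d+1}|\le 2k$.
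\end{theorem}

Let us compare this with the earlier results.
For Conjecture~\ref{conj:simplex} they leave the range $dk/(d-1)\le n\le 2k-d+1$ whenever $d\ge3$ and $n<n_0(d)$.
For Conjecture~\ref{conj:cluster}, Theorem~\ref{thm:currier} also omits $d=2$.
To our knowledge, Conjecture~\ref{conj:strong} was known only for $k=d+1$ or for large $n$.
Theorem~\ref{thm:main} covers all the remaining cases.

\begin{corollary}
Conjectures~\ref{conj:simplex}, \ref{conj:cluster} and~\ref{conj:strong} are true.
The last two also hold when $n=(d+1)k/d$.
\end{corollary}

\begin{proof}
The sets $F_0,\dots,F_{d+1}$ of Theorem~\ref{thm:main} form a strong $d$-simplex, and $F_1,\dots,F_{d+1}$ form a $d$-simplex-cluster.
\end{proof}

\subsection{Minimal covers}

We work with complements.
Put $\ell:=n-k$, $r:=d+1$ and $\G:=\{[n]\setminus F:F\in\F\}\subseteq\binom{[n]}{\ell}$.
The assumptions on the parameters become $r\ge3$ and $\ell+r\le n\le r\ell$, which force $\ell\ge2$.
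Also $\binom{n-1}{k-1}=\binom{n-1}{\ell}$, and a star becomes a family of the form $\binom{[n]\setminus\{z\}}{\ell}$.

A $d$-simplex becomes a minimal cover of $[n]$ by $r$ sets.
We say that $A_1,\dots,A_r\in\G$ form a \emph{strong $r$-cover} with \emph{witness} $A_0\in\G$ if
\begin{enumerate}
\item[(i)] $A_1\cup\dots\cup A_r=[n]$;
\item[(ii)] for each $i\in[r]$, some point of $A_i$ lies in none of the sets $A_h$ with $0\le h\le r$, $h\ne i$;
\item[(iii)] $|A_0\cap A_1\cap\dots\cap A_r|\ge 2\ell-n$.
\end{enumerate}
These conditions say exactly that the complements form the configuration in Theorem~\ref{thm:main}.
Note that (iii) is automatic when $n\ge2\ell$.

The central case is the one in which $r-1$ sets are already large enough to cover $[n]$.

\begin{theorem}\label{thm:cover}
Let $r\ge3$ and $\ell+r\le n\le (r-1)\ell$.
If $\G\subseteq\binom{[n]}{\ell}$ has no strong $r$-cover, then $|\G|\le\binom{n-1}{\ell}$, with equality only if $\G=\binom{[n]\setminus\{z\}}{\ell}$ for some $z$.
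\end{theorem}

For larger $n$ every cover by $r$ sets is minimal, and the only difficulty is to find a witness.

\begin{proposition}\label{prop:rest}
The conclusion of Theorem~\ref{thm:cover} also holds when $r\ge3$, $n\ge \ell+r$ and $(r-1)\ell<n\le r\ell$.
\end{proposition}

Theorem~\ref{thm:main} is the union of Theorem~\ref{thm:cover} and Proposition~\ref{prop:rest}.

\subsection{A weighted inequality for traces}\label{sec:traces}

Our plan comes from Han's bound \cite{Han} for families with a given matching number, which adapts an argument of Frankl \cite{F13}.
There a shifted family is split according to its traces on a small set.
A shadow inequality relates the sets with empty trace to those with a one-point trace, and a weighted inequality for nested, cross-dependent families completes the count.
We use the same three steps.
Since shifting is not available for simplices, we choose the small set at random, and we obtain the nested families from the shadow relation itself.

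We write $A+x$ for $A\cup\{x\}$ and $A-y$ for $A\setminus\{y\}$.
For $A\in\G$ and $x\notin A$, let
\[
Y(A,x):=\{y\in A: A-y+x\in\G\}.
\]
Fix integers $\ell\ge2$, $s\ge1$, $j\ge2$ and $0\le e\le \ell-2$ such that
\begin{equation}\label{eq:par}
N:=s\ell-e\ge\ell,\qquad n=N+j,\qquad r=j+s-1,\qquad\text{and}\quad s,e\ge2\ \text{ if } j=2.
\end{equation}
Let $X\subseteq[n]$ have $j$ points, let $U:=[n]\setminus X$, and let $\G(\emptyset)$ consist of the members of $\G$ disjoint from $X$.
For $A\in\G(\emptyset)$ and $x\in X$, the set $Y(A,x)$ records which sets in the shadow of $A$ extend to members with trace $\{x\}$.

Call $A\in\G(\emptyset)$ \emph{good} if we can choose points $y_x\in Y(A,x)$, $x\in X$, that are not all equal, and \emph{bad} otherwise.
Since $j\ge2$, a bad set is of exactly one of two types.
It has \emph{type 1} if $Y(A,x)=\emptyset$ for some $x\in X$.
It has \emph{type 2}, with \emph{special point} $y$, if $Y(A,x)=\{y\}$ for all $x\in X$.
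An $\ell$-set outside $\G$ is \emph{missing}.

Now identify $U$ with $\Z_N$ and consider the arcs $I_i:=\{i,i+1,\dots,i+\ell-1\}$ for $i\in\Z_N$.
An index $i$ is called good, bad or missing according to $I_i$.
When $j=2$, we call $i$ a \emph{twin} if $I_i$ and $I_{i+1}$ both have type 2, with special points $i$ and $i+\ell$ respectively.
When $j\ge3$, no index is called a twin.

\begin{theorem}\label{thm:ineq}
Assume \eqref{eq:par}, and suppose that $\G\subseteq\binom{[n]}\ell$ has no strong $r$-cover.
For any choice of $X$ and any identification of $U$ with $\Z_N$, the numbers $m$ of missing indices, $b$ of bad indices and $\tau$ of twins satisfy
\[
Nm+\ell(b-\tau)\ge N\ell .
\]
\end{theorem}

The closest earlier argument is Currier's \cite{Cur}.
He also builds a simplex from sets that differ from one member in a single point, and counts on Katona's cycle \cite{Kat}.
The range of Theorem~\ref{thm:currier} lies within our case $s\le2$, $j\ge3$.
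The extension to all $s$, and the twins that are needed for $j=2$, are the main additions here.
Dividing the arcs into covers by repeating one arc goes back to Frankl \cite{F76}, and weighting members by the degrees of their $(k-1)$-subsets to Chv\'atal \cite{Chv} and to Frankl and F\"uredi \cite{FF}.

\section{Proof of Theorem~\ref{thm:ineq}}

We first show how to turn $s$ members of $\G(\emptyset)$ into a strong $r$-cover.

\begin{lemma}\label{lem:build}
Assume \eqref{eq:par}.
Let $A,A_2,\dots,A_s\in\G(\emptyset)$, and for each $x\in X$ let $y_x\in Y(A,x)$ and $B_x:=A-y_x+x$.
If the $r$ sets $B_x$ $(x\in X)$ and $A_2,\dots,A_s$ cover $[n]$, then they form a strong $r$-cover with witness $A$.
\end{lemma}

\begin{proof}
Among all these sets, including $A$, only $B_x$ contains $x$.
Next let $2\le i\le s$.
As $(s-1)\ell<N$, some point of $U$ lies outside $A$ and outside every $A_h$ with $h\neq i$.
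This point lies in no $B_x$, because $B_x\cap U\subseteq A$.
So it lies in $A_i$, and (ii) holds.

For (iii), note that $A$ and the sets $B_x$ have at least $\ell-j$ common points, all in $U$.
If $s=1$, then $N=\ell$ and $\ell-j=2\ell-n$.
If $s=2$, then $A_2$ omits $N-\ell$ points of $U$, so at least $\ell-j-(N-\ell)=2\ell-n$ common points remain.
If $s\ge3$, then $n>2\ell$.
\end{proof}

The sets $B_x$ cover $X\cup A$ when the points $y_x$ are not all equal, and they cover $X\cup(A-y)$ when all of them equal $y$.
So a family with no strong $r$-cover has the following two properties.
\begin{enumerate}
\item[(P1)] If $A$ is good, then no $s-1$ members of $\G(\emptyset)$ cover $U\setminus A$.
\item[(P2)] If $A$ has type 2 with special point $y$, then no $s-1$ members of $\G(\emptyset)$ cover $U\setminus(A-y)$.
\end{enumerate}
Property (P1) is the analogue of cross-dependence, for the good sets and $s-1$ copies of the larger family $\G(\emptyset)$.

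\begin{proof}[Proof of Theorem~\ref{thm:ineq}]
Since $b\ge\tau$, we may assume that $m<\ell$.
An arc of type 2 has only one special point, which cannot be both its first and its last point.
Hence no two twins are consecutive, and the pairs $\{i,i+1\}$ with $i$ a twin are disjoint.

\medskip
\noindent\emph{Case 1: some index is good.}
By rotating, assume that $0$ is good.
Define $\varphi:\Z\to\Z$ by
\[
\varphi(p):=\max\{0,p-e\}\quad\text{for }0\le p<s\ell,\qquad \varphi(p+s\ell):=\varphi(p)+N .
\]
Each increment $\varphi(p+1)-\varphi(p)$ is $0$ or $1$, and exactly $e$ of any $s\ell$ consecutive increments are $0$.
Every nonzero element of $\Z_N$ is the image of exactly one $p$ modulo $s\ell$.

For a residue $c$ modulo $\ell$, consider the $s$ arcs $I_{\varphi(c+h\ell)}$ with $0\le h<s$.
They cover $U$, because the starting points advance by at most $\ell$ in each step and by $N$ in $s$ steps.
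Call $c$ \emph{clean} if none of these arcs is missing.
The index $0$ is not missing, so at least $\ell-m$ residues are clean.
By (P1), all arcs of a clean residue are bad, and in particular their indices are nonzero.
Thus the clean residues give a set $Q$ of bad indices with
\[
|Q|\ge s(\ell-m).
\]

We claim that no twin $i$ has both $i$ and $i+1$ in $Q$.
Suppose otherwise.
Then $j=2$, so $e\ge2$, and we may take $1\le i\le N-2$.
Put $p:=i+e$, so that $\varphi(p)=i$ and $\varphi(p+1)=i+1$.
The residues of $p$ and $p+1$ are both clean.
As $e>0$, there is an $h$ with $0\le h<s$ and $\varphi(p+(h+1)\ell)-\varphi(p+h\ell)\le\ell-1$.
Set
\[
t_g:=\varphi(p+g\ell)\quad(0\le g\le h),\qquad t_g:=\varphi(p+g\ell+1)\quad(h<g\le s).
\]
Then $t_0=i$, $t_s=N+i+1$, and $0\le t_{g+1}-t_g\le\ell$ for all $g$.
So the arcs $I_{t_1},\dots,I_{t_{s-1}}$, none of which is missing, cover
\[
\{i+\ell,\dots,i+N\}=U\setminus(I_i-i).
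\]
This contradicts (P2) and proves the claim.

Each twin therefore gives a bad index outside $Q$, and different twins give different indices.
Hence $b-\tau\ge s(\ell-m)$.
Since $s\ell\ge N$,
\[
Nm+\ell(b-\tau)\ge Nm+N(\ell-m)=N\ell .
\]

\medskip
\noindent\emph{Case 2: no index is good.}
Now $b=N-m$, and the required inequality reads
\begin{equation}\label{eq:nogood}
\ell\tau\le m(N-\ell).
\end{equation}
We may assume that $\tau\ge1$, so that $j=2$, $s\ge2$ and $2\le e\le\ell-2$.
For a twin $i$ and $0\le c<e$, the arcs $I_{i+h\ell-c}$ with $1\le h\le s-1$ cover $\{i+\ell,\dots,i+N\}$.
By (P2), one of these arcs is missing.

Apply this with $c\in\{0,1\}$.
A missing index and a value of $h$ determine $i-c$.
They then determine $(i,c)$, as no two twins are consecutive.
It follows that $2\tau\le m(s-1)$.
If $s\ge3$ or $e\le\ell/2$, then $N-\ell=(s-1)\ell-e\ge(s-1)\ell/2$, and \eqref{eq:nogood} follows.

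It remains to treat $s=2$ and $e>\ell/2$, where $N-\ell=\ell-e\ge2$.
Here every twin $i$ gives a block of $e$ consecutive missing indices ending at $i+\ell$.
The endpoints of these blocks are at distance at least $2$ from each other, and the blocks do not fill the cycle because $m<\ell$.
Hence $m\ge e+2(\tau-1)$.
If $\tau=1$, then $m(\ell-e)\ge2e>\ell$.
If $\tau\ge2$, then $m<\ell$ gives
\[
m(\ell-e)\ge\ell(m-e)\ge\ell(2\tau-2)\ge\ell\tau .
\]
So \eqref{eq:nogood} holds in both cases.
\end{proof}

\section{Proof of Theorem~\ref{thm:cover}}

We begin by choosing the parameters.
The assumption $\ell+r\le n\le(r-1)\ell$ implies $\ell\ge2$, and it can be written as
\begin{equation}\label{eq:range}
\ell-1\le n-r-1\le(r-1)(\ell-1)-2 .
\end{equation}
Define $s$, $e$ and $j$ by
\[
n-r-1=s(\ell-1)-e,\qquad 0\le e\le\ell-2,\qquad j:=r+1-s .
\]
Then $N:=n-j=s\ell-e$.
By \eqref{eq:range} we have $1\le s\le r-1$, so $j\ge2$, and $e=0$ if $s=1$, so $N\ge\ell$.
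If $j=2$, then $s=r-1\ge2$ and \eqref{eq:range} gives $e\ge2$.
Thus \eqref{eq:par} holds.
If $\ell=2$, then $s=n-r-1\le r-3$ and so $j\ge4$.
Consequently,
\begin{equation}\label{eq:jl}
\ell\ge4\quad\text{if } j=2,\qquad\qquad j(\ell-1)\ge2\ell\quad\text{if } j\ge3.
\end{equation}

Choose an $\ell$-set $A$ uniformly at random, and then a uniformly random point $x\notin A$.
Let
\[
\mu:=\Pr(A\notin\G),\qquad \nu_h:=\Pr\big(A\in\G\text{ and }|Y(A,x)|=h\big).
\]
Next choose $X$, and the identification of $U$ with $\Z_N$, uniformly at random.
Each pair $(I_i,X)$ is then a uniformly random pair of disjoint sets of sizes $\ell$ and $j$.
Let $\beta_1$ and $\beta_2$ be the probabilities that $I_0$ is a member of type 1 and of type 2, and let $\theta$ be the probability that $0$ is a twin.
We need two estimates.
The first is the shadow count.

\begin{proposition}\label{prop:shadow}
We have $\ell\nu_0+\frac{\ell-1}2\nu_1\le\mu$.
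Equality holds only if every $(\ell+1)$-set contains exactly $1$, $2$ or $\ell+1$ members of $\G$.
\end{proposition}

\begin{proof}
The set $S:=A+x$ is a uniformly random $(\ell+1)$-set, and $A$ is uniform among its $\ell$-subsets.
If $A\in\G$, then $S$ contains exactly $|Y(A,x)|+1$ members.
Let $\sigma_h$ be the probability that $S$ contains exactly $h$ members.
Then $\nu_h=\frac{h+1}{\ell+1}\sigma_{h+1}$, and
\[
\mu=\sum_{h=0}^{\ell}\frac{\ell+1-h}{\ell+1}\,\sigma_h=\sigma_0+\sum_{h=0}^{\ell-1}\frac{\ell-h}{h+1}\,\nu_h .
\]
Keep only the terms containing $\nu_0$ and $\nu_1$.
\end{proof}

\begin{proposition}\label{prop:type2}
We have $\ell(\beta_2-\theta)\le\frac{j(\ell-1)}2\nu_1$.
Equality holds only if
\begin{equation}\label{eq:thin}
\text{whenever $A\in\G$ has $Y(A,x)=\{y\}$ for one point $x\notin A$, it has $Y(A,x)=\{y\}$ for all $x\notin A$.}
\end{equation}
\end{proposition}

\begin{proof}
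Suppose first that $j\ge3$, so that $\theta=0$.
Considering one random point of $X$ shows that $\beta_2\le\nu_1$, with strict inequality if \eqref{eq:thin} fails.
The assertion now follows from \eqref{eq:jl}.

Now let $j=2$.
Choose a uniformly random $(\ell-1)$-set $K$, and then distinct random points $v,v',x,x'\notin K$.
Call a pair $\{v,x\}$ \emph{linked} if the members of $\G$ contained in $K+v+x$ are exactly $K+v$ and $K+x$.
This relation is symmetric, and it holds if and only if $K+v\in\G$ and $Y(K+v,x)=\{v\}$.
Let
\begin{align*}
p_1&:=\Pr(\{v,x\}\text{ is linked}),\\
p_2&:=\Pr(\{v,x\}\text{ and }\{v,x'\}\text{ are linked}),\\
p_4&:=\Pr(\{v,x\},\{v,x'\},\{v',x\}\text{ and }\{v',x'\}\text{ are linked}).
\end{align*}
Since $v$ is a uniformly random point of the uniformly random $\ell$-set $K+v$, we have $\nu_1=\ell p_1$ and $\beta_2=\ell p_2$.
Taking $K=I_0\cap I_1$, $v=0$, $v'=\ell$ and $X=\{x,x'\}$ shows that $\theta=p_4$.

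If the event defining $p_2$ occurs and the event defining $p_4$ does not, then one of $x,x'$ is linked to $v$ but not to $v'$.
By symmetry, for each of $x$ and $x'$ this has probability $p_1-p_2$.
Hence $p_2-p_4\le2(p_1-p_2)$, and
\[
\beta_2-\theta=\ell p_2-p_4\le(\ell-1)p_1-(\ell-3)(p_1-p_2).
\]
As $\ell\ge4$ and $p_1\ge p_2$, we obtain $\ell(\beta_2-\theta)\le(\ell-1)\nu_1$.
Equality forces $p_1=p_2$, which is \eqref{eq:thin}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cover}]
The union bound gives $\beta_1\le j\nu_0$.
Take expectations in Theorem~\ref{thm:ineq}, divide by $N$, and apply Propositions~\ref{prop:type2} and~\ref{prop:shadow}.
This yields
\begin{equation}\label{eq:chain}
\ell\le N\mu+\ell\beta_1+\ell(\beta_2-\theta)\le N\mu+j\Big(\ell\nu_0+\frac{\ell-1}2\nu_1\Big)\le(N+j)\mu=n\mu .
\end{equation}
Therefore $|\G|\le(1-\ell/n)\binom n\ell=\binom{n-1}\ell$.

Now suppose that $|\G|=\binom{n-1}\ell$, so that every step of \eqref{eq:chain} is an equality.
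Then \eqref{eq:thin} holds, and moreover:
\begin{enumerate}
\item[(a)] every $(\ell+1)$-set contains exactly $1$, $2$ or $\ell+1$ members of $\G$;
\item[(b)] for each $A\in\G$, at most one point $x\notin A$ has $Y(A,x)=\emptyset$.
\end{enumerate}
Here (b) comes from $\beta_1=j\nu_0$ and $j\ge2$.
Call a member $A$ \emph{thin} if $|Y(A,x)|=1$ for some $x$, and \emph{thick} otherwise.

We first show that some member is thick.
If not, then by (a) and \eqref{eq:thin} every $(\ell+1)$-set contains exactly two members.
So $2/(\ell+1)=(n-\ell)/n$, that is, $(n-\ell-2)(\ell-1)=2$.
Hence $n=6$, $\ell\in\{2,3\}$ and $|\G|=10$.
By \eqref{eq:thin}, each member $A$ determines a set $K=A-y$, and every set $K+x$ with $x\notin K$ is a member that determines the same $K$.
Thus $\G$ is a disjoint union of families $\{K+x:x\notin K\}$, each of size $7-\ell$.
This is impossible for $\ell=3$ because $4\nmid10$.
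It is impossible for $\ell=2$ because any two such families share a member.

By (a), if $A$ is thick then each $Y(A,x)$ is $\emptyset$ or $A$.
In the latter case all $\ell$-subsets of $A+x$ are members, and they are thick by \eqref{eq:thin}.
Any two $\ell$-sets are connected by exchanges of single points.
So if no thick member had an empty $Y(A,x)$, we would have $\G=\binom{[n]}\ell$, which is false.

Hence there are a thick member $A$ and a point $z\notin A$ with $Y(A,z)=\emptyset$.
Let $y\in A$ and $x\notin A+z$.
By (b) we have $Y(A,x)=A$, so $A':=A-y+x$ is a thick member.
Since $A'-x+z=A-y+z\notin\G$, we have $x\notin Y(A',z)$, and thus $Y(A',z)=\emptyset$.
Repeating this step shows that every $\ell$-subset of $[n]\setminus\{z\}$ belongs to $\G$.
By its size, $\G$ has no other members.
\end{proof}

\section{Proof of Proposition~\ref{prop:rest}}

We use Frankl's theorem on $r$-wise intersecting families, stated for complements.
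For the case of equality see also \cite{MV}.

\begin{theorem}\cite{F76,MV}\label{thm:frankl}
Let $r\ge3$ and $\ell+r\le n\le r\ell$.
Suppose that no $r$ members of $\G\subseteq\binom{[n]}\ell$, distinct or not, cover $[n]$.
Then $|\G|\le\binom{n-1}\ell$, with equality only if $\G=\binom{[n]\setminus\{z\}}{\ell}$ for some $z$.
\end{theorem}

\begin{proof}[Proof of Proposition~\ref{prop:rest}]
Write $n=(r-1)\ell+a$ with $1\le a\le\ell$.
Then $n>2\ell$, so condition (iii) is automatic.
Suppose that $\G$ has no strong $r$-cover, that $|\G|\ge\binom{n-1}\ell$, and that $\G$ is not of the form $\binom{[n]\setminus\{z\}}{\ell}$.
We derive a contradiction.
The density $\rho:=|\G|/\binom n\ell$ satisfies $\rho\ge1-\ell/n>1/2$.

\medskip
\noindent\emph{Case 1: $a\ge2$.}
By Theorem~\ref{thm:frankl}, some $A_1,\dots,A_r\in\G$ cover $[n]$.
Let $Z_i$ be the set of points covered by $A_i$ alone, so that $|Z_i|\ge a$.
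A member containing none of the sets $Z_i$ would be a witness.
Hence every member contains some $Z_i$, and
\[
\rho\le\sum_{i=1}^r q(|Z_i|),\qquad\text{where}\quad q(h):=\frac{\ell(\ell-1)\cdots(\ell-h+1)}{n(n-1)\cdots(n-h+1)}<(r-1)^{-h}.
\]
If $r\ge4$, this gives $\rho<r/(r-1)^2\le4/9$.
If $r=3$ and $a\ge3$, it gives $\rho<3/8$.
Both contradict $\rho>1/2$.

So $r=3$ and $n=2\ell+2$.
At least $2n-3\ell=\ell+4$ points are covered only once, so some $|Z_i|\ge(\ell+4)/3$.
Since $2^{(\ell+4)/3}\ge\ell+1$ for all $\ell\ge2$,
\[
\rho\le2q(2)+\frac1{\ell+1}=\frac{\ell^2+\ell+1}{(\ell+1)(2\ell+1)}<\frac{\ell+2}{2\ell+2}=1-\frac\ell n,
\]
again a contradiction.

\medskip
\noindent\emph{Case 2: $a=1$.}
Partition $[n]$ uniformly at random into a point $z$ and $\ell$-sets $P_1,\dots,P_{r-1}$, called the \emph{parts}.
The expected number of missing parts is at most $(r-1)\ell/n<1$, so we may fix a partition with all parts in $\G$.
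Let $\mathcal L:=\{A-z: z\in A\in\G\}$, which is nonempty by our assumptions on $\G$.
Let $\mathcal D$ be the family of $\ell$-subsets of $[n]\setminus\{z\}$ that contain a member of $\mathcal L$ and are not parts.

Suppose that some $D\in\mathcal D$ belongs to $\G$, and take $C\in\mathcal L$ with $C\subset D$.
Every part has a point outside $D$, so $C+z,P_1,\dots,P_{r-1}$ form a strong $r$-cover with witness $D$.
Hence $\mathcal D\cap\G=\emptyset$, and $|\G|\ge\binom{n-1}\ell$ gives $|\mathcal D|\le|\mathcal L|$.

Each $C\in\mathcal L$ lies in $n-\ell$ of the $\ell$-subsets of $[n]\setminus\{z\}$, and at most one of these is a part.
So $C$ lies in at least $n-\ell-1=(r-2)\ell\ge\ell$ members of $\mathcal D$.
On the other hand, each member of $\mathcal D$ contains at most $\ell$ members of $\mathcal L$.
As $|\mathcal D|\le|\mathcal L|$, all these bounds are attained.
Thus $r=3$, every member of $\mathcal L$ lies inside a part, and every $(\ell-1)$-subset of a member of $\mathcal D$ belongs to $\mathcal L$.

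Take $C\in\mathcal L$, say with $C\subset P_1$, and take $w\in C$ and $v\in P_2$.
Then $C+v\in\mathcal D$, so $C+v-w$ belongs to $\mathcal L$ and lies inside $P_2$.
This forces $C=\{w\}$, so $\ell=2$ and $n=5$.
Write $P_1=\{w,w'\}$ and $P_2=\{v,v'\}$.
The same argument shows that $\mathcal L$ contains $\{v\}$ and $\{v'\}$, and then also $\{w'\}$.
Now $\{z,w\}$, $\{z,w'\}$ and $\{v,v'\}$ form a strong $3$-cover with witness $\{z,v'\}$, which is the final contradiction.
\end{proof}

\end{document}
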